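\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bg}{\bar{g}}
\newcommand{\bn}{\bar{\nabla}}
\newcommand{\De}{\mathbf{e}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[Collapsing vacuum spacetimes]{Nonlinear stability of collapsing vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To decide whether collapse can be a stable feature of the vacuum Einstein equations, we study self-similar spacetimes whose slices are compact quotients of two-step Ricci nilsolitons. Under an explicit inequality, satisfied by examples in every spatial dimension $n\geq46$, we prove that these spacetimes are nonlinearly stable to the future. No symmetry is assumed, and the cosmological constant is zero. On products of sixteen or more Heisenberg manifolds, we deduce that an open set of vacuum data have developments that begin in a curvature singularity and are future complete.
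\end{abstract}
\maketitle

\section{Introduction}

In \cite{AM11}, Andersson and Moncrief prove that the Lorentz cone $-dt^2+t^2\gamma$ over a closed negative Einstein manifold $(M^n,\gamma)$ is future stable as a solution of the vacuum Einstein equations, provided that $\gamma$ is linearly stable and has a smooth moduli space. (For the hyperbolic case in dimension three, see \cite{AM04}.) The slices of such a cone have volume of order $t^n$, which is the fastest growth that the equations allow.

This paper treats the opposite regime, in which $t^{-n}$ times the volume tends to zero and the rescaled slices collapse. Collapse has a central place in the picture of long-time behavior proposed by Fischer--Moncrief \cite{FM02} and Anderson \cite{And01}, and Lott \cite{Lott18} analyzes it under a priori curvature bounds. Whether it can be stable is another matter. The global existence theorems of Choquet-Bruhat--Moncrief \cite{CBM01} and Branding--Fajman--Kr\"oncke \cite{BFK19} concern collapsing solutions, but only for perturbations invariant under a circle or a torus. Ringstr\"om \cite{Rin15} shows that homogeneous solutions on the three-torus are unstable even within the $T^2$-symmetric class. Without symmetry, stability of slowly expanding closed cosmologies has recently been proved by Bernhardt \cite{Ber25} and Bernhardt--Fajman--Wyatt \cite{BFW26}. There the expansion is isotropic and is driven by matter. We know of no published theorem that establishes the future stability, without symmetry, of a collapsing vacuum solution with closed slices.

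We prove such a theorem in high dimensions. For example, let $M$ be a compact quotient of the product of $r$ three-dimensional Heisenberg groups. For $r>3$, the metric
\begin{equation}\label{Heis}
-dt^2+\sum_{j=1}^r\Big\{t^{2/3}(dx_j^2+dy_j^2)+\frac{2(r-3)}{9}\,t^{-2/3}(dz_j-x_j\,dy_j)^2\Big\}
\end{equation}
on $(0,\infty)\times M$ is Ricci flat. Its slices have volume of order $t^{n/9}$, where $n=3r$, and a third of their directions contract. Suppose that $r\geq16$. We show that all vacuum data close to those of (\ref{Heis}) at $t=1$ have future complete developments, each asymptotic to (\ref{Heis}) on the quotient by a nearby lattice. If $r\geq20$, their curvature is $O(t^{-2})$. The general result, Theorem~\ref{Main}, applies in every dimension $n\geq46$.

In Theorem~\ref{Global}, we combine this with the big bang theorem of Oude Groeniger--Petersen--Ringstr\"om \cite{OPR} to control an open set of vacuum developments in both time directions. Results of this kind are known in the presence of a scalar field \cite{FU,OPR}. In vacuum, Rodnianski--Speck \cite{RS22} and Fournodavlos--Rodnianski--Speck \cite{FRS23} control the past of perturbed Kasner solutions, also in high dimensions.

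The proof splits the metric into its spatial average and an oscillatory part, as in \cite{FOOW,Ber25}. The average is controlled by the linear stability of the nilsoliton. The oscillatory part is damped by the growth of volume, which we capture by a corrected energy of the kind used in \cite{CBM01,AM11}. The main difficulty is that invariant vector fields on a nilmanifold do not commute with the wave operator. Each commutation with one of them may cost a power of $t$, and Sobolev embedding requires more than $n/2$ commutations, whereas the volume grows at most like $t^{n/9}$. We avoid this loss by commuting with an elliptic operator built from the averaged metric. It commutes exactly with the averaged Laplacian, and in a suitable gauge it varies slowly in time.

Here is the plan of the paper. Section~\ref{Background} describes the model spacetimes. Section~\ref{Flow} introduces the gauge. Sections~\ref{Waves} and~\ref{Average} estimate the oscillatory part and the average, respectively. (See Propositions~\ref{Decay} and~\ref{Converge}.) Section~\ref{Stability} contains the two main theorems, and Section~\ref{Open} lists some questions that remain.

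\section{Background and motivation}\label{Background}

\subsection{Collapse in the Einstein flow}

Vacuum data on a closed manifold $M^n$ consist of a Riemannian metric and a symmetric $2$-tensor that satisfy the vacuum constraint equations. All data in this paper are smooth, and the second fundamental form has positive trace on expanding slices. Along an expanding foliation of constant mean curvature $\theta$, the quantity $\theta^n\operatorname{Vol}$ is nonincreasing, and it is constant only for Lorentz cones \cite{FM02}. We say that a family of expanding slices \emph{collapses} if $(\max\theta)^n\operatorname{Vol}\to0$.

\begin{question}\label{Q}
Is there a collapsing vacuum spacetime with closed slices that is future asymptotically stable under all small perturbations of its data?
\end{question}

\subsection{Two-step nilsolitons}

Let $N$ be a simply connected two-step nilpotent Lie group, and fix an inner product $\langle\cdot,\cdot\rangle$ on its Lie algebra $\fn$. Put $\fz=[\fn,\fn]$ and $\fv=\fz^\perp$, with $q=\dim\fv$, $m=\dim\fz$, and $n=q+m$. Let $(Z_\alpha)$ be an orthonormal basis of $\fz$. Define $j:\fz\to\mathfrak{so}(\fv)$ by $\langle j(Z)X,X'\rangle=\langle[X,X'],Z\rangle$. By \cite{Eb94}, one has $\nabla_YY=0$ for all $Y\in\fv\cup\fz$, the Ricci endomorphism preserves $\fv$ and $\fz$, and
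\begin{equation}\label{Ricci}
\Rc|_{\fv}=\frac12\sum_\alpha j(Z_\alpha)^2,\qquad
\langle\Rc Z,Z'\rangle=-\frac14\tr\big(j(Z)j(Z')\big).
\end{equation}
The inner product is called \emph{optimal} if $\Rc$ is scalar on $\fv$ and on $\fz$. Apart from a few exceptional pairs $(q,m)$, a generic two-step algebra has such an inner product \cite{Eb08,Nik}.

Define
\[
a=\frac{2m}{q+4m},\qquad b=-\frac{q}{q+4m},\qquad P=\frac{mq}{q+4m},
\]
and let $p=aI_{\fv}\oplus bI_{\fz}$. Then
\[
0<a<\tfrac12,\qquad b=2a-1<0,\qquad \tr p=\tr p^2=P,
\]
and $I-p$ is a derivation of $\fn$. By (\ref{Ricci}), $\tr\Rc|_\fv=-2\tr\Rc|_\fz$. So the Ricci endomorphism of an optimal inner product is a negative multiple of $p$, and the metric is a nilsoliton in the sense of Lauret \cite{Lau01}.

From now on, we assume that $\langle\cdot,\cdot\rangle$ is optimal and that
\begin{equation}\label{Threshold}
P>5+4(\rho-a),\qquad\text{where }\rho=\max\{a,|b|\}.
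\end{equation}
If $q\leq2m$, then $\rho=a$ and the condition is just $P>5$. An equivalent form of (\ref{Threshold}) is
\[
\nu_0:=\tfrac12(P-|b|-4\rho)>2-a.
\]
We scale the inner product so that $\Rc=-(P-1)p$. We also fix a lattice $\Gamma\subset N$ and put $M=\Gamma\backslash N$.

\begin{example}\label{ExHeis}
For the product of $r$ Heisenberg groups, $a=|b|=1/3$, $P=r/3$, and $\nu_0=(r-5)/6$. Thus (\ref{Threshold}) holds if $r\geq16$.
\end{example}

\begin{example}\label{ExAll}
Given $n\geq46$, let $q=2\lfloor n/3\rfloor$ and $m=n-q$. Then $30\leq q\leq2m$ and $16\leq m\leq q-1$. The edges of the complete graph on $q$ vertices can be partitioned into $q-1$ perfect matchings. Choose $m$ of these, and set $[X_i,X_l]=Z_\alpha$ when $i<l$ and $\{i,l\}$ lies in the $\alpha$th one. The other brackets of basis vectors vanish. The maps $j(Z_\alpha)$ are complex structures that are mutually orthogonal for the trace form. So the inner product making this basis orthonormal is optimal. Lattices exist by Malcev's criterion. Finally, $1/P=1/m+4/q\leq47/240<1/5$, so (\ref{Threshold}) holds.
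\end{example}

\subsection{Nilsolitons as models of collapse}

Let $\gamma(t)$ be a family of left-invariant metrics, regarded as positive symmetric operators on $\fn$. Put $\bg=-dt^2+\gamma(t)$, $k=\frac12\gamma^{-1}\gamma'$, and $\theta=\tr k$. The spatial part of $\Rc(\bg)$, as an endomorphism of $\fn$, is
\begin{equation}\label{Evol}
\mathcal{E}=k'+\theta k+\Rc(\gamma).
\end{equation}
The other components are $\Rc(\bg)(\partial_t,\partial_t)=-\theta'-\tr k^2$ and $\Rc(\bg)(\partial_t,\cdot)=\operatorname{div}k$. If $\gamma$ and $k$ preserve $\fv$ and $\fz$, then $\operatorname{div}k=0$, as one sees by computing in an eigenbasis of $k$.

For $\gamma_0(t)=t^{2p}$, one has $k=p/t$ and $\Rc(\gamma_0)=-(P-1)p/t^2$. This gives the following.

\begin{proposition}
The metric $g_0=-dt^2+\gamma_0(t)$ on $(0,\infty)\times M$ is Ricci flat. Its slices have mean curvature $P/t$ and volume proportional to $t^P$.
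\end{proposition}

In Example~\ref{ExHeis}, this is (\ref{Heis}). We claim no novelty for these exact solutions; Riemannian metrics of the same form appear in \cite{GLPS}.

\subsection{Big bang formation}

The following is the vacuum case of \cite[Theorem~12]{OPR}. It is used only in Theorem~\ref{Global}.

\begin{theorem}[Oude Groeniger--Petersen--Ringstr\"om]\label{Bang}
Let $\Sigma$ be a closed parallelizable manifold of dimension at least three with a reference metric, and let $0<\sigma_0<1$. There is an integer $d$ such that for every $\zeta_0>0$, there is $\zeta_1>0$ with the following property. Consider vacuum data on $\Sigma$ with metric $\gamma$, Weingarten map $k$, and constant mean curvature $\theta>\zeta_1$. Put $\mathcal{K}=k/\theta$ and $\mathcal{H}=\gamma(\theta^{\mathcal{K}}\cdot,\theta^{\mathcal{K}}\cdot)$. Suppose that
\[
\|\mathcal{H}^{-1}\|_{C^0}+\|\mathcal{H}\|_{H^d}+\|\mathcal{K}\|_{H^d}<\zeta_0,
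\]
and that the eigenvalues of $\mathcal{K}$ satisfy $|p_I-p_J|>\zeta_0^{-1}$ and $p_I+p_J-p_K<1-\sigma_0$ for all $I\neq J$ and all $K$. Then in the maximal globally hyperbolic development, every past-directed causal geodesic is incomplete, and the Kretschmann scalar blows up along every past-inextendible causal curve.
\end{theorem}

\section{A modified Einstein flow and its linearization}\label{Flow}

Let $E_1,\dots,E_n$ be a fixed left-invariant frame, orthonormal for $\langle\cdot,\cdot\rangle$. Together with the Haar probability measure on $M$, it defines Sobolev norms $\|\cdot\|_r$ and an $L^2$ product $(\cdot,\cdot)$. Left-invariant vector fields are skew adjoint for this product. Fix an even integer $\ell=2s>n/2+2$.

Let $\Pi$ denote the operator that averages the components of a tensor over $M$, in a left-invariant frame completed by $\partial_t$. A tensor is \emph{homogeneous} if it equals its average. Note that $\Pi$ commutes with $\partial_t$ and that $\Pi E_i=0$. Given $\bg=-dt^2+\gamma(t)$, we measure spacetime tensors by their components in a left-invariant orthonormal frame of $dt^2+\gamma(t)$.

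\subsection{The flow}

Write $g=\bg+h$, and let $\bn$ be the connection of $\bg$. The difference of the two Levi-Civita connections is
\[
\Theta^\lambda_{\mu\nu}=\tfrac12g^{\lambda\kappa}(\bn_\mu h_{\nu\kappa}+\bn_\nu h_{\mu\kappa}-\bn_\kappa h_{\mu\nu}),
\]
and
\begin{equation}\label{Diff}
\Rc(g)_{\mu\nu}=\Rc(\bg)_{\mu\nu}+\bn_\lambda\Theta^\lambda_{\mu\nu}-\bn_\mu\Theta^\lambda_{\lambda\nu}+(\Theta*\Theta)_{\mu\nu}.
\end{equation}
Here $*$ denotes linear combinations of contractions. Put $V_\nu=g^{\alpha\beta}(\bn_\alpha h_{\beta\nu}-\frac12\bn_\nu h_{\alpha\beta})$. Commuting derivatives in (\ref{Diff}) gives
\begin{equation}\label{Identity}
2\Rc(g)_{\mu\nu}=2\Rc(\bg)_{\mu\nu}-g^{\alpha\beta}\bn_\alpha\bn_\beta h_{\mu\nu}+\bn_\mu V_\nu+\bn_\nu V_\mu+Q_{\mu\nu},
\end{equation}
where
\[
Q=g^{-1}*\Rm(\bg)*h+g^{-1}*g^{-1}*\bn h*\bn h.
\]

The usual wave gauge fixes $\bg$ and imposes $V=0$. We instead let $\bg$ be the average of $g$, and require only that $V$ be homogeneous. Thus we solve
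\begin{equation}\label{MEF}
2\Rc(g)_{\mu\nu}=\bn_\mu(V-\xi)_\nu+\bn_\nu(V-\xi)_\mu,\qquad\Pi h=0,
\end{equation}
for $\gamma$, $h$, and a homogeneous $1$-form $\xi$. Gauge source functions go back to Friedrich \cite{Fr85}. Finite-dimensional families of them are treated as unknowns by Hintz--Vasy \cite{HV18}.

For vacuum data $(\mathring g,\mathring k)$ on $M$, define
\begin{equation}\label{Eps}
\ve=\|\mathring g-\gamma_0(1)\|_{\ell+1}+\|\mathring k-\tfrac12\gamma_0'(1)\|_\ell.
\end{equation}

\begin{proposition}\label{Local}
If $\ve$ is small, the data have a smooth vacuum development $g=\bg+h$, defined for $t$ near $1$, in which $\Pi h=0$ and $V$ is homogeneous. At $t=1$,
\[
|\gamma-\gamma_0|+|\gamma'-\gamma_0'|+|\Rc(\bg)|+\|h\|_{\ell+1}+\|\bn h\|_\ell\leq C\ve.
\]
There is $c_n>0$ with the following property. The solution extends beyond $T<\infty$ if, on $[1,T)$, one has $|h|\leq c_n$ and the quantities $\gamma$, $\gamma^{-1}$, $\gamma'$, $\|h\|_{\ell+1}$, and $\|\bn h\|_\ell$ are bounded.
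\end{proposition}

\begin{proof}
Put $\zeta=(\gamma'',\xi')$. By (\ref{Identity}), the first equation in (\ref{MEF}) has the following form in the frame $(\partial_t,E_i)$:
\begin{equation}\label{Reduced}
g^{00}\partial_t^2h+2g^{0i}E_i\partial_th+g^{ij}E_iE_jh=\mathcal{B}(\gamma,h)\zeta+\mathcal{F}(\gamma,\gamma',\xi,h,\partial_th,Eh).
\end{equation}
Here $\mathcal{B}$ and $\mathcal{F}$ are smooth, and $\mathcal{B}$ acts linearly on $\zeta$. When $h=0$, the $ij$, $0i$, and $00$ components of $\mathcal{B}\zeta$ are $\gamma''_{ij}$, $\xi_i'$, and $2\xi_0'-\gamma^{ij}\gamma''_{ij}$. So $\mathcal{B}(\gamma,0)$ is invertible. In a $\gamma$-orthonormal frame, $\mathcal{B}$ is a universal function of $h$. Hence $\Pi(\mathcal{B}/g^{00})$ is invertible whenever $|h|\leq2c_n$, for a suitable $c_n$.

Divide (\ref{Reduced}) by $g^{00}$ and average. The condition $\Pi\partial_t^2h=0$ then determines $\zeta$. One integration by parts removes the second derivatives from the averages. Thus $\zeta$ is a smooth function of $(\gamma,\gamma',\xi)$ and of finitely many averages of smooth functions of $(\gamma,\gamma',\xi,h,\partial_th,Eh)$. On bounded subsets of $H^{\ell+1}\times H^\ell$, its dependence on $(h,\partial_th)$ is Lipschitz for the norm of $H^1\times L^2$.

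Substituting for $\zeta$, we obtain a quasilinear wave equation for $h$ coupled to an ordinary differential equation for $(\gamma,\gamma',\xi)$. The standard iteration, which is bounded in $H^{\ell+1}\times H^\ell$ and contracts in $H^1\times L^2$, applies to this system. (See \cite{Rin09}.) It yields a unique solution, with a lifespan controlled by the size of the data, and smoothness persists. By construction $\Pi\partial_t^2h=0$, so the conditions $\Pi h=\Pi\partial_th=0$ propagate.

At $t=1$, set $\gamma=\Pi\mathring g$, $\gamma'=2\Pi\mathring k$, $g_{ij}=\mathring g_{ij}$, $\partial_tg_{ij}=2\mathring k_{ij}$, and $h_{0\mu}=0$. Then
\[
V_0=-\tfrac12\partial_th_{00}+W_0,\qquad V_i=-\partial_th_{0i}+W_i,
\]
where $W$ is determined by the data and $\|W\|_\ell\leq C\ve$. Take $\xi=\Pi W$, and choose $\partial_th_{0\mu}$, of mean zero, so that $V=\xi$. For the data of $g_0$, the procedure gives $\zeta=(\gamma_0'',0)$. The initial bounds follow.

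By (\ref{MEF}) and the contracted Bianchi identity, $V-\xi$ satisfies a linear wave equation without source. At $t=1$ it vanishes, and the constraint equations force its time derivative to vanish too. Hence $V=\xi$ and $\Rc(g)=0$ throughout. In particular, $\xi$ is bounded when $\bn h$ is, which gives the continuation criterion.
\end{proof}

\subsection{The linearization}

Every inner product on $\fn$ can be written uniquely as
\[
\gamma=\psi^TG\psi,\qquad G=A\oplus B,\qquad\psi=I+\chi.
\]
Here $A$ and $B$ are positive operators on $\fv$ and $\fz$, and $\chi$ maps $\fv$ to $\fz$ and vanishes on $\fz$. The map $\psi$ is an automorphism of $\fn$. We use the variables
\[
\tau=\log t,\qquad x=t^{-2p}G,\qquad w=\tfrac12x^{-1}x_\tau,
\]
in which $g_0$ becomes the fixed point $x=I$, $\chi=0$. Since $\chi'\chi=0$, differentiation gives
\begin{equation}\label{kBlocks}
\tilde k:=\psi k\psi^{-1}=\frac{p+w}{t}+\frac12\chi'+Y,\qquad Y=\frac12A^{-1}(\chi')^TB:\fz\to\fv.
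\end{equation}
Note that $Y$ is the $G$-adjoint of $\chi'/2$.

Fix $\nu$ with $2-a<\nu<\nu_0$. Let $e_0=\partial_t$, and let $e_1,\dots,e_n$ be a left-invariant $\gamma$-orthonormal frame with $e_i'=-ke_i$. This frame is parallel along $\partial_t$. From now on, we identify a tensor with its array of components in this frame, so that $\bn_{e_0}=\partial_t$. Write $\De f=(e_1f,\dots,e_nf)$ and $\Delta=\sum e_i^2$, and put
\[
\cN(t)=\|\partial_th\|_\ell+\|\De h\|_\ell.
\]
In the rest of this section and in Sections~\ref{Waves} and~\ref{Average}, we consider a solution from Proposition~\ref{Local} that satisfies
\begin{equation}\label{Boot}
|x-I|+|w|+|\chi|+t|\chi'|\leq\delta,\qquad|\Rc(\bg)|\leq t^{-2},\qquad\cN\leq\delta t^{-\nu}
\end{equation}
on $[1,T)$. The first inequality uses the fixed norm on $\fn$. The number $\delta$ is small, and $\ve\leq\delta$. Constants may depend on $\fn$, $\Gamma$, $\ell$, and $\nu$, but not on $\delta$, $\ve$, or $T$.

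By (\ref{kBlocks}), each eigenvalue of $tk$ is within $C\delta$ of $a$ or $b$, and $|t\theta-P|\leq C\delta$. The structure constants of the frame $(e_i)$ are $O(t^{b-2a})=O(t^{-1})$, and their time derivatives are $O(t^{-2})$ because $e_i'=-ke_i$. By (\ref{Evol}), $k'=O(t^{-2})$. The Gauss, Codazzi, and Ricci equations then give $\Rm(\bg)=O(t^{-2})$. Moreover,
\[
\bn_{e_i}=e_i+\omega_i,\qquad\omega_i=S_i+K_i,\qquad t(|S_i|+|K_i|)+t^2(|S_i'|+|K_i'|)\leq C.
\]
The matrices $S_i$ and $K_i$ depend only on $t$. The first is the spatial connection and is skew. The second acts on each index of a tensor by the rule
\begin{equation}\label{Boost}
(K_if)_0=-k_{ij}f_j,\qquad(K_if)_j=-k_{ij}f_0.
\end{equation}
Since $N$ is unimodular, $\sum\bn_{e_i}e_i=\theta\partial_t$. Thus
\[
\bg^{\alpha\beta}\bn_\alpha\bn_\beta h=-\partial_t^2h-\theta\partial_th+\Delta h+2\omega_ie_ih+\omega_i\omega_ih.
\]
The components of $\bn^2h$ are $\partial_t^2h$, $e_i\partial_th$, and $e_ie_jh$, up to terms $O(t^{-1})(\partial_th,\De h)+O(t^{-2})h$ with homogeneous coefficients.

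Put $U=g^{-1}-\bg^{-1}$. In (\ref{Identity}), the left side vanishes, while $\Rc(\bg)$ and $\bn V$ are homogeneous. We conclude that
\begin{equation}\label{Wave}
\begin{split}
(1-U^{00})\partial_t^2h={}&-\theta\partial_th+(\delta^{ij}+U^{ij})e_ie_jh+2U^{0i}e_i\partial_th\\
&+2\omega_ie_ih+F+F_0,
\end{split}
\end{equation}
where $F_0$ is homogeneous and
\[
F=-Q+O(t^{-2})h+O(t^{-1})*U*(\partial_th,\De h)+O(t^{-2})*U*h.
\]

\section{Decay of the oscillatory part}\label{Waves}

The idea of this section is to commute (\ref{Wave}) with the Laplacian of the normalized metric $\psi^Tx\psi$, which stays close to a fixed metric. Choose a $\gamma$-orthonormal basis consisting of vectors $X_i$ that are $\gamma$-orthogonal to $\fz$ and vectors $T_\alpha\in\fz$. Define
\[
\Lambda=-t^{2a}\sum X_i^2-t^{2b}\sum T_\alpha^2,\qquad\dot\Lambda_s=\partial_t(\Lambda^s).
\]
These operators act on each component of a tensor and annihilate constants. We write $Zf=(Z_1f,\dots,Z_mf)$.

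\begin{lemma}\label{Operators}
One has $[\Lambda,\Delta]=0$. For $0\leq r\leq\ell$ and $f$ of mean zero,
\begin{gather}
\|\De f\|_r\asymp t^{-a}\|f\|_{r+1}+t^{-b}\|Zf\|_r\leq Ct^{|b|}\|f\|_{r+1},\label{O1}\\
\|\Lambda^sf\|_0\asymp\|f\|_\ell,\qquad\|\De\Lambda^sf\|_0\asymp\|\De f\|_\ell,\label{O2}\\
\|\dot\Lambda_sf\|_0\leq C\delta t^{-1}\|f\|_\ell,\qquad\|\De\dot\Lambda_sf\|_0\leq C\delta t^{-1}\|\De f\|_\ell.\label{O3}
\end{gather}
For $r=0,1$,
\begin{equation}\label{O4}
\|[\Lambda^s,e_i]f\|_r\leq Ct^{-a}\|Zf\|_{\ell-1+r}.
\end{equation}
\end{lemma}

\begin{proof}
Both $\Lambda$ and $\Delta$ are linear combinations of $\sum X_i^2$ and the central operator $\sum T_\alpha^2$. So they commute.

By (\ref{Boot}), the form $\sum e_i\otimes e_i$ is comparable to $t^{-2a}\sum E_i\otimes E_i+t^{-2b}\sum Z_\alpha\otimes Z_\alpha$. Together with the Poincar\'e inequality, this gives (\ref{O1}).

In the frame $(E_i)$, the coefficients of $\Lambda$ are smooth functions of $(x,\chi)$. They are within $C\delta$ of those of $-\sum E_i^2$, and their time derivatives are $O(\delta/t)$. Hence for $r=0,1$,
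\[
\|\Lambda^sf\|_r\asymp\|f\|_{\ell+r},\qquad\|\dot\Lambda_sf\|_r\leq C\delta t^{-1}\|f\|_{\ell+r}.
\]
Each $Z_\alpha$ commutes with both operators, so (\ref{O2}) and (\ref{O3}) follow from (\ref{O1}).

Finally, modulo $\fz$, the vector $e_i$ has size $O(t^{-a})$ in the fixed norm, and all brackets lie in $\fz$. Thus $[\Lambda^s,e_i]=t^{-a}\sum\mathcal{P}_\alpha Z_\alpha$, where the $\mathcal{P}_\alpha$ have order at most $\ell-1$ and bounded coefficients. This is (\ref{O4}).
\end{proof}

Set $\eta=\delta t^{-1}+t^{a-2}$. Because $\nu>2-a$, one has
\begin{equation}\label{Small}
\cN\leq t^{1-a}\cN\leq\delta t^{-1}\leq\eta.
\end{equation}
Lemma~\ref{Operators} and the usual product and composition estimates in $H^\ell$ give
\begin{equation}\label{Basic}
\begin{gathered}
\|h\|_{\ell+1}+\|U\|_\ell\leq Ct^a\cN\leq C\delta,\qquad\|Zh\|_\ell\leq Ct^b\cN,\\
\|\bn h\|_\ell+\|\partial_tU\|_{L^\infty}+\|\De U\|_{L^\infty}\leq C\cN,\\
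\|F\|_\ell\leq C(t^{a-2}\cN+\cN^2)\leq C\eta\cN.
\end{gathered}
\end{equation}

\begin{lemma}\label{Second}
One has $\|\bn^2h\|_{\ell-1}\leq Ct^{|b|}\cN$ and $|\Rc(\bg)|\leq Ct^{1-a}\cN^2$.
\end{lemma}

\begin{proof}
By (\ref{O1}), the terms $e_ie_jh$ and $e_i\partial_th$ are bounded in $H^{\ell-1}$ by $Ct^{|b|}\cN$. Apply $I-\Pi$ to (\ref{Wave}). This removes $F_0$ and leaves $\partial_t^2h$ unchanged, so
\[
\|\partial_t^2h\|_{\ell-1}\leq C\delta\|\partial_t^2h\|_{\ell-1}+Ct^{|b|}\cN.
\]
The first claim follows.

By (\ref{Diff}),
\[
0=\Rc(\bg)+\mathcal{L}h+U*\bn^2h+g^{-1}*g^{-1}*\bn h*\bn h,
\]
where $\mathcal{L}$ is a linear differential operator with homogeneous coefficients. Since $\Pi h=0$ at all times, $\Pi\mathcal{L}h=0$. Averaging and using $a+|b|=1-a$ proves the second claim.
\end{proof}

Define $u=\Lambda^sh$ and $v=\Lambda^s\partial_th$. By (\ref{O2}),
\[
\mathsf{E}_0:=\|v\|_0^2+\|\De u\|_0^2\asymp\cN^2,\qquad\|u\|_0\leq Ct^a\cN.
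\]

\begin{lemma}\label{Commuted}
The tensors $u$ and $v$ satisfy $\partial_tu=v+R_1$ and
\[
(1-U^{00})\partial_tv=-\theta v+(\delta^{ij}+U^{ij})e_ie_ju+2U^{0i}e_iv+2\omega_ie_iu+R_2,
\]
where $t^{-a}\|R_1\|_0+\|\De R_1\|_0+\|R_2\|_0\leq C\eta\cN$.
\end{lemma}

\begin{proof}
We have $R_1=\dot\Lambda_sh$, which is controlled by (\ref{O3}). Apply $\Lambda^s$ to (\ref{Wave}). Since $\Lambda^sF_0=0$ and $[\Lambda^s,\Delta]=0$,
\begin{align*}
R_2={}&(1-U^{00})\dot\Lambda_s\partial_th+\Lambda^sF+2\omega_i[\Lambda^s,e_i]h\\
&+[\Lambda^s,U^{00}]\partial_t^2h+2[\Lambda^s,U^{0i}]e_i\partial_th+[\Lambda^s,U^{ij}]e_ie_jh\\
&+2U^{0i}[\Lambda^s,e_i]\partial_th+U^{ij}\big([\Lambda^s,e_i]e_jh+e_i[\Lambda^s,e_j]h\big).
\end{align*}
The first two terms are $O(\eta\cN)$ in $L^2$, by (\ref{O3}) and (\ref{Basic}). By (\ref{O4}), the third is $O(t^{-1-a+b}\cN)=O(t^{a-2}\cN)$.

On the second line, we use $\|[\Lambda^s,U]f\|_0\leq C\|U\|_\ell\|f\|_{\ell-1}$ and Lemma~\ref{Second}. The resulting bound is $Ct^{1-a}\cN^2$.

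On the third line, (\ref{O1}), (\ref{O4}), and $\|Zh\|_\ell\leq Ct^b\cN$ show that each factor multiplying $U$ is $O(t^{-a}\cN)$ in $L^2$. So this line is $O(\cN^2)$. Now apply (\ref{Small}).
\end{proof}

A pointwise bound for $K_ie_iu$ would lose a factor of order $\sqrt P$. We remove this factor by exchanging two derivatives, a device that Koiso \cite{Koi79} uses for Einstein metrics.

\begin{lemma}\label{Koiso}
One has $\|K_ie_iu\|_0\leq(2\rho/t+C\eta)\|\De u\|_0$.
\end{lemma}

\begin{proof}
Let $f$ be a $1$-form of mean zero, and put $D_j=k_{ij}e_i$. By (\ref{Boost}),
\[
\|K_ie_if\|_0^2=\Big\|\sum_jD_jf_j\Big\|_0^2+\sum_j\|D_jf_0\|_0^2.
\]
Two integrations by parts give
\[
\Big\|\sum_jD_jf_j\Big\|_0^2=\sum_{j,l}(D_lf_j,D_jf_l)-\sum_{j,l}([D_l,D_j]f_j,f_l).
\]
The first sum is at most $\sum_{j,l}\|D_lf_j\|_0^2$. The second is at most $Ct^{-3}\|\De f\|_0\|f\|_0\leq Ct^{a-3}\|\De f\|_0^2$ in absolute value. The operator norm of $k$ is at most $(\rho+C\delta)/t$. Hence
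\[
\|K_ie_if\|_0^2\leq t^{-2}\big((\rho+C\delta)^2+Ct^{a-1}\big)\|\De f\|_0^2.
\]
As $\rho\geq1/3$, this implies $\|K_ie_if\|_0\leq(\rho/t+C\eta)\|\De f\|_0$. Apply this to each of the two indices of $u$.
\end{proof}

We now define the energy. With $c=P+|b|$ and a constant $c_1$, put
\begin{align*}
\mathsf{E}={}&((1-U^{00})v,v)+((\delta^{ij}+U^{ij})e_iu,e_ju)-2(S_ie_iu,u)\\
&+\frac ct((1-U^{00})v,u)+\frac{c_1}{t^2}\|u\|_0^2.
\end{align*}
The third and fourth terms are bounded by $Ct^{-1}\|u\|_0\mathsf{E}_0^{1/2}$. So we can fix $c_1$ such that, for all $t\geq1$,
\begin{equation}\label{Coercive}
\mathsf{E}\asymp\cN^2,\qquad|\mathsf{E}-\mathsf{E}_0|\leq Ct\eta\cN^2.
\end{equation}

Let $\equiv$ denote equality up to $O(\eta\cN^2)$. We differentiate the terms of $\mathsf{E}$ using Lemma~\ref{Commuted}, the estimates (\ref{Small}) and (\ref{Basic}), and the identity $\partial_te_i=e_i\partial_t-k_{ij}e_j$. After integration by parts, in which every derivative of $U$ produces an error term, we get
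\begin{align*}
\frac{d}{dt}((1-U^{00})v,v)&\equiv-2\theta\|v\|_0^2-2((\delta^{ij}+U^{ij})e_ju,e_iv)+4(\omega_ie_iu,v),\\
\frac{d}{dt}((\delta^{ij}+U^{ij})e_iu,e_ju)&\equiv2((\delta^{ij}+U^{ij})e_iv,e_ju)-2k_{ij}(e_iu,e_ju).
\end{align*}
The operator $S_ie_i$ is symmetric, because $S_i$ and $e_i$ are skew and commute. Using also $\|u\|_0\leq Ct^a\cN$, we find that
\begin{align*}
\frac{d}{dt}(S_ie_iu,u)&\equiv2(S_ie_iu,v),\\
\frac{d}{dt}\Big[\frac1t((1-U^{00})v,u)\Big]&\equiv\frac1t\big(\|v\|_0^2-\|\De u\|_0^2\big),\\
\frac{d}{dt}\Big[\frac1{t^2}\|u\|_0^2\Big]&\equiv0.
\end{align*}
Adding these gives
\[
\mathsf{E}'\equiv-\frac{2P-c}{t}\|v\|_0^2-\frac ct\|\De u\|_0^2-2k_{ij}(e_iu,e_ju)+4(K_ie_iu,v).
\]
Now $-2k\leq2(|b|+C\delta)/t$ and $2P-c=c-2|b|=P-|b|$. By Lemma~\ref{Koiso} and (\ref{Coercive}),
\[
\mathsf{E}'\leq-\frac{P-|b|-4\rho}{t}\,\mathsf{E}_0+C\eta\cN^2\leq\Big(-\frac{2\nu_0}{t}+\frac{C\delta}{t}+Ct^{a-2}\Big)\mathsf{E}.
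\]
The function $t^{a-2}$ is integrable on $[1,\infty)$. Taking $C\delta<2(\nu_0-\nu)$ and recalling Lemma~\ref{Second}, we arrive at the following estimate.

\begin{proposition}\label{Decay}
If (\ref{Boot}) holds with $\delta$ small, then on $[1,T)$,
\[
\cN\leq C\ve t^{-\nu},\qquad|\Rc(\bg)|\leq C\ve^2t^{-2-\sigma},\qquad\text{where }\sigma=2\nu-3+a.
\]
\end{proposition}

Note that $1-a<\sigma<P-2+a$.

\section{Spectral bounds for the averaged metric}\label{Average}

\subsection{The horizontal distribution}

Conjugating (\ref{Evol}) by $\psi$ gives
\begin{equation}\label{Conj}
\tilde k'-[\chi',\tilde k]+\theta\tilde k+t^{-2}\Rc(x)=\psi\mathcal{E}\psi^{-1}.
\end{equation}
Here we used that $\psi$ and $t^{I-p}$ are automorphisms, so that $\psi\Rc(\gamma)\psi^{-1}=t^{-2}\Rc(x)$. By Proposition~\ref{Decay}, the right side has $G$-norm at most $C\ve t^{-2-\sigma}$. The endomorphism $\Rc(x)$ is block diagonal. The diagonal blocks of $[\chi',\tilde k]$ are $-Y\chi'$ and $\chi'Y$, and its block from $\fz$ to $\fv$ vanishes.

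The block of (\ref{Conj}) from $\fz$ to $\fv$ therefore gives, in the fixed norm,
\[
|Y'+\theta Y|\leq C\ve t^{b-a-2-\sigma}.
\]
The integrating factor is $\sqrt{\det G}\asymp t^P$, and $P+b-a-1-\sigma>0$. Hence
\begin{equation}\label{Chi}
|Y|\leq C\ve t^{b-a-1-\sigma},\qquad|\chi'|\leq Ct^{2(a-b)}|Y|\leq C\ve t^{-a-\sigma}.
\end{equation}
Since $a+\sigma>1$, the second bound is integrable. Also $|\chi'||Y|\leq C\ve^2t^{-2-2\sigma}$. So the diagonal blocks of (\ref{Conj}) become
\begin{equation}\label{ODE}
w_\tau+(P-1+\tr w)(p+w)+\Rc(x)=O(\ve e^{-\sigma\tau}).
\end{equation}

\subsection{The nilsoliton as a fixed point}

We bound the spectrum of the linearization of (\ref{ODE}) through a quadratic form, as is done for Ricci flow at nilsolitons in \cite{GIK06}.

Write $x=e^{2y}$, where $y$ lies in the space $\mathfrak{p}$ of block diagonal symmetric operators with the trace inner product. Let $\mu$ be the bracket of $\fn$, with norm $|\mu|^2=\sum_{i,j}|\mu(E_i,E_j)|^2$. The group $\operatorname{GL}(\fn)$ acts on brackets by change of basis, with derivative
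\[
\pi(y)\mu=y\mu(\cdot,\cdot)-\mu(y\cdot,\cdot)-\mu(\cdot,y\cdot).
\]
The operator $\pi(y)$ is symmetric when $y$ is. For every nilpotent bracket $\mu$ and every symmetric $y_1$, the Ricci endomorphism $\Rc_\mu$ of the fixed inner product satisfies
\begin{equation}\label{Moment}
\tr(\Rc_\mu y_1)=\tfrac14\langle\pi(y_1)\mu,\mu\rangle;
\end{equation}
see \cite{Lau11}. We have $\Rc(x)=e^{-y}\Rc_{e^y\cdot\mu}e^y$, and $\Rc_\mu=-(P-1)p$ commutes with $y$. Differentiating (\ref{Moment}), we obtain
\[
\Rc(x)=-(P-1)p+Ly+O(|y|^2),
\]
where $L:\mathfrak{p}\to\mathfrak{p}$ is given by
\[
\tr\big((Ly)y_1\big)=\tfrac12\langle\pi(y)\mu,\pi(y_1)\mu\rangle.
\]
Thus $L$ is symmetric and nonnegative, and its kernel consists of the derivations in $\mathfrak{p}$. Since $\pi(p)\mu=-\mu$, formula (\ref{Moment}) also gives $Lp=2(P-1)p$.

The linearization of the left side of (\ref{ODE}) yields the equation
\[
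y_{\tau\tau}+(P-1)y_\tau+(\tr y_\tau)p+Ly=0.
\]
Write $y=y^0p+y^\perp$ with $y^\perp\perp p$. The equation takes the triangular form
\begin{align*}
y^\perp_{\tau\tau}+(P-1)y^\perp_\tau+Ly^\perp&=0,\\
y^0_{\tau\tau}+(2P-1)y^0_\tau+2(P-1)y^0&=-\tr y^\perp_\tau.
\end{align*}
Its characteristic exponents are $-1$, $-2(P-1)$, and the roots of $X^2+(P-1)X+l$, where $l\geq0$ runs over the eigenvalues of $L$ on $p^\perp$. So zero has algebraic multiplicity $\dim\ker L$, and all other exponents have negative real part. Moreover, if $y\in\ker L$, then $e^y$ is an automorphism and $\Rc(e^{2y})=-(P-1)p$. We have shown the following.

\begin{lemma}\label{Spectrum}
In the variables $z=(y,y_\tau)$, equation (\ref{ODE}) has the form
\[
z_\tau=\mathcal{A}z+\mathcal{R}(z)+O(\ve e^{-\sigma\tau}),
\]
with $\mathcal{R}$ smooth and $\mathcal{R}(z)=O(|z|^2)$. Both $\mathcal{A}$ and $\mathcal{R}$ vanish on $\mathcal{Z}_0=\ker L\times\{0\}$. This subspace has an $\mathcal{A}$-invariant complement $\mathcal{Z}_-$, on which the spectrum of $\mathcal{A}$ has negative real part.
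\end{lemma}

Decompose $z=z_0+z_-$ accordingly. Then $|\mathcal{R}(z)|\leq C|z||z_-|\leq C\delta|z_-|$. For some $\lambda$ with $0<\lambda<1-a$, there is a Euclidean norm on $\mathcal{Z}_-$ in which $\langle\mathcal{A}z_-,z_-\rangle\leq-2\lambda|z_-|^2$. Recall that $\sigma>1-a>\lambda$. For small $\delta$, Gronwall's inequality gives
\[
|z_-|\leq C\ve e^{-\lambda\tau},\qquad\text{and hence}\qquad|\partial_\tau z_0|\leq C\ve e^{-\lambda\tau}.
\]
We combine this with (\ref{Chi}).

\begin{proposition}\label{Converge}
If (\ref{Boot}) holds with $\delta$ small, then on $[1,T)$,
\[
|x-I|+|w|+|\chi|+t|\chi'|\leq C\ve.
\]
If $T=\infty$, then $\chi$ has a limit $\chi_\infty$, and there is a derivation $y_\infty\in\mathfrak{p}$ such that $|x-e^{2y_\infty}|+|w|\leq C\ve t^{-\lambda}$.
\end{proposition}

\section{Nonlinear stability}\label{Stability}

\subsection{The future}

We can now answer Question~\ref{Q}. By Example~\ref{ExAll}, the next theorem applies in every dimension $n\geq46$.

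\begin{theorem}\label{Main}
Let $N$ be a simply connected two-step nilpotent Lie group with an optimal metric satisfying (\ref{Threshold}), and let $M=\Gamma\backslash N$ be a compact quotient. Fix an even integer $\ell>n/2+2$ and a number $\nu\in(2-a,\nu_0)$. There are $\ve_0,\lambda,C>0$ with the following property.

For any vacuum data on $M$ whose distance (\ref{Eps}) from the data of $g_0$ is $\ve\leq\ve_0$, the future of $M$ in the maximal globally hyperbolic development is $[1,\infty)\times M$ with a metric $g=-dt^2+\gamma(t)+h$. The metrics $\gamma(t)$ are left invariant, and the following statements hold.
\begin{enumerate}
\item $t^{-a}\|h\|_{\ell+1}+\|\bn h\|_\ell+t^{b}\|\bn^2h\|_{\ell-1}\leq C\ve t^{-\nu}$.
\item There is an automorphism $\varphi$ of $\fn$ with $|\varphi-I|\leq C\ve$ such that
\[
|\gamma-\varphi^*\gamma_0|_\gamma+t\,|\partial_t(\gamma-\varphi^*\gamma_0)|_\gamma\leq C\ve t^{-\lambda}.
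\]
\item The spacetime is future causally geodesically complete.
\item The slices collapse. Their volume is comparable to $t^P$, their diameter is at most $Ct^a$, and $t$ times their mean curvature tends uniformly to $P$.
\item If $\nu>2+|b|$, then $|\Rm(g)|\leq Ct^{-2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\delta$ small enough for Sections~\ref{Waves} and~\ref{Average}, and so that (\ref{Basic}) gives $|h|\leq c_n$. If $\ve$ is small compared with $\delta$, then (\ref{Boot}) holds strictly at $t=1$. Let $[1,T)$ be the maximal interval on which the solution exists and satisfies (\ref{Boot}). Propositions~\ref{Decay} and~\ref{Converge} improve each inequality in (\ref{Boot}) by a factor of two. The continuation criterion of Proposition~\ref{Local} then shows that $T=\infty$. Statement (1) follows from (\ref{Basic}), Lemma~\ref{Second}, and Proposition~\ref{Decay}.

Put $\varphi=e^{y_\infty}(I+\chi_\infty)$. The $G$-norm of $\chi-\chi_\infty$ is at most $C\ve t^{b-a}=C\ve t^{a-1}$. By (\ref{Chi}), the $G$-norms of $t\chi'$ and $tY$ are at most $C\ve t^{-\sigma}$. So (2) follows from Proposition~\ref{Converge} and (\ref{kBlocks}).

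The second fundamental form of a slice differs from $k$ by $O(|\bn h|+|h|/t)=o(t^{-1})$. This gives (4). Statement (5) follows from (1), because
\[
|\Rm(g)|\leq C\big(|\Rm(\bg)|+|\bn^2h|+|\bn h|^2\big).
\]

To prove (3), consider a future-inextendible causal geodesic with affine parameter $\varsigma$, and put $\beta=dt/d\varsigma>0$. The slices are compact and spacelike, so $t\to\infty$ along the geodesic. The spatial part $\mathbf{v}$ of its velocity satisfies $|\mathbf{v}|_\gamma^2\leq(1+C\ve)\beta^2$. The geodesic equation gives
\[
\frac{d\beta}{d\varsigma}=-\gamma(k\mathbf{v},\mathbf{v})+O(|\bn h|\beta^2)\leq\frac{|b|+C\ve}{t}\,\beta^2.
\]
Thus $\beta=O(t^{|b|+C\ve})$. For small $\ve$ the exponent is less than $1$, so $\int dt/\beta=\infty$.

Finally, in the maximal development, every point to the future of $M$ lies on a timelike geodesic issuing from $M$. By (3), that geodesic stays in the image of $[1,\infty)\times M$. So this region is the whole future of $M$.
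\end{proof}

\begin{remark}
The limit $-dt^2+\varphi^*\gamma_0$ is the model $g_0$ on the quotient by the lattice $\varphi(\Gamma)$. In Example~\ref{ExHeis}, one may choose $\nu>2+|b|$ as soon as $r\geq20$.
\end{remark}

\begin{remark}
The theorem covers infinite-dimensional families of inhomogeneous data. Indeed, one may add any small transverse traceless tensor to the second fundamental form of $g_0$, and then solve the Lichnerowicz equation by the implicit function theorem. The linearization of that equation is a positive multiple of $-\Delta$ plus a positive constant.
\end{remark}

\subsection{The past and the future}

Let $N$ be the product of $r\geq16$ Heisenberg groups, with its standard orthonormal basis. We construct solutions that are close to $g_0$ on one slice and have a Kasner-like past.

Let $D$ be a diagonal derivation, with entries $(\alpha_j,\beta_j,\alpha_j+\beta_j)$ on the $j$th factor. Then $\tr(pD)=0$. We require that $\tr D=0$ and $\tr D^2=P/(P-1)$. These conditions define a sphere in a vector space of dimension $2r-1$. Put
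\[
\mathcal{K}_\infty=\frac{p+(P-1)D}{P}.
\]
If $\alpha_j=-\beta_j$ is independent of $j$, then each entry of $\mathcal{K}_\infty$ has absolute value less than $1/r+1/\sqrt{2r}<1/4$. Equality of two entries confines $D$ to an affine hyperplane. So after moving $D$ slightly within the sphere, we may assume that the entries are distinct and still less than $1/4$ in absolute value.

For $\kappa>0$ and $\varsigma<0$, define
\begin{equation}\label{Family}
e^{(P-1)f}=\frac{\kappa}{(P-1)\sinh(-\kappa\varsigma)},\qquad\gamma=e^{2fp+2\kappa\varsigma D},\qquad dt=e^{Pf}d\varsigma.
\end{equation}
Then $k=e^{-Pf}(f_\varsigma p+\kappa D)$, $\theta=Pf_\varsigma e^{-Pf}$, and $\Rc(\gamma)=-(P-1)e^{-2f}p$. The momentum constraint holds because $\gamma$ and $k$ are diagonal. The equation $\mathcal{E}=0$ and the Hamiltonian constraint reduce, respectively, to
\[
f_{\varsigma\varsigma}=(P-1)e^{2(P-1)f},\qquad(P-1)^2\big(f_\varsigma^2-e^{2(P-1)f}\big)=\kappa^2.
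\]
Both are satisfied, so (\ref{Family}) defines a vacuum spacetime. As $\kappa\to0$, its data at $\varsigma_*=-1/(P-1)$ converge to those of $g_0$ at $t=1$, since $f(\varsigma_*)\to0$ and $f_\varsigma(\varsigma_*)\to1$.

Now fix $\kappa$ and let $\varsigma\to-\infty$. Then $f_\varsigma\to\kappa/(P-1)$ and $\mathcal{K}=k/\theta\to\mathcal{K}_\infty$, both exponentially fast. Moreover,
\[
\log\theta=-\frac{P\kappa\varsigma}{P-1}+O(1),\qquad fp+\kappa\varsigma D=\frac{P\kappa\varsigma}{P-1}\mathcal{K}_\infty+O(1).
\]
Hence $\theta\to\infty$, while $\mathcal{H}=\exp2(fp+\kappa\varsigma D+\mathcal{K}\log\theta)$ and its inverse stay bounded. So there is one $\zeta_0$ for which all slices with sufficiently negative $\varsigma$ satisfy the hypotheses of Theorem~\ref{Bang}, with $\sigma_0=1/4$.

\begin{theorem}\label{Global}
Let $M$ be a compact quotient of the product of $r\geq16$ Heisenberg groups. There is a nonempty set of vacuum data on $M$, open in the $C^\infty$ topology among all vacuum data, whose maximal globally hyperbolic developments have the following properties.
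\begin{enumerate}
\item To the future, they satisfy the conclusions of Theorem~\ref{Main}. In particular, they are future causally geodesically complete.
\item Every past-directed causal geodesic is incomplete, and the Kretschmann scalar blows up along it.
\end{enumerate}
Consequently, these developments have no $C^2$ extension.
\end{theorem}

\begin{proof}
Choose $\kappa$ so that the data of (\ref{Family}) at $\varsigma_*$ have $\ve<\ve_0$. Theorem~\ref{Main} applies to a neighborhood of these data, which gives (1).

Choose $\varsigma_1<\varsigma_*$ so that the slice $\varsigma=\varsigma_1$ satisfies the hypotheses of Theorem~\ref{Bang}, including $\theta>\zeta_1$. By Cauchy stability \cite{Rin09}, the developments of data near those at $\varsigma_*$ contain a neighborhood of this slice. On that neighborhood, they are as close to (\ref{Family}) as we wish in any prescribed $C^j$ norm. The linearized mean curvature operator of the slice is, up to sign, $-\Delta+\tr k^2$, which is invertible. So the implicit function theorem gives a nearby Cauchy hypersurface with the same constant mean curvature, whose induced data are close to those at $\varsigma_1$. The hypotheses of Theorem~\ref{Bang} are strict inequalities, so they hold there. This proves (2).

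A $C^2$ extension would contain a timelike geodesic that leaves the development in finite proper time, with bounded Kretschmann scalar \cite{Rin09}. Statements (1) and (2) exclude this in both time directions.
\end{proof}

\section{Questions for further research}\label{Open}

Our results say nothing about spatial dimension three, where the models $g_0$ do not exist, and we do not claim that (\ref{Threshold}) is sharp. Three problems suggest themselves.

\begin{enumerate}
\item Find the true threshold. Heuristically, a gravitational wave traveling in a central direction has energy density of order $t^{-P-b}$. This is negligible compared with $t^{-2}$ only when $P>2+|b|$. We have no proof of stability or instability when (\ref{Threshold}) fails.
\item Treat nilsolitons of higher step, and unimodular solvsolitons. For these, we know of no replacement for the operator $\Lambda$.
\item Decide whether $g_0$ also attracts large perturbations, at least among solutions whose curvature is $O(t^{-2})$.
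\end{enumerate}

\end{document}
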